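\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tail}{\bar\varphi}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Notes on the p-spin glass in a magnetic field:\\ the closing of the overlap gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
These notes deal with Ising p-spin glasses, pure or mixed, in a uniform field $h$. We prove that above a threshold, which is independent of the temperature, the Parisi measure has connected support. The replica symmetric formula is then exact precisely when the de Almeida-Thouless condition holds. Otherwise the measure consists of two atoms joined by a positive smooth density, and no finite number of symmetry breaking steps is exact. For the pure model with covariance $q^p/2$ we show that the threshold is sharp and lies at
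\[
h^2=p\log p+\tfrac12\,p\log\log p+O(p).
\]
Below it the smallest overlap is an isolated atom at every temperature, and the de Almeida-Thouless criterion fails. Both statements have a zero temperature counterpart, which for even $p$ locates the field where message passing starts to find approximate ground states.
\end{abstract}

\section{Introduction}

In these notes we ask which form of replica symmetry breaking solves the p-spin glass \cite{GM,Gardner} in a magnetic field. Agliari, Barra, Burioni and Di Biasio \cite{ABBD} introduce the model with a field, set the field to zero, and obtain the replica symmetric (RS) and one-step (1-RSB) free energies from a Hamilton-Jacobi equation whose potential is assumed to vanish. The Parisi formula \cite{Guerra,Talagrand,Panchenko} removes such assumptions. However, it does not say what the minimizing measure looks like, and hence when these expressions are correct.

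At zero field this has been settled by Zhou \cite{Zhou1,Zhou2}: for $p\ge3$ the model is RS, then 1-RSB, then has support $\{0\}\cup[q,q']$, so that broken symmetry always comes with a gap. For the Sherrington-Kirkpatrick (SK) model, Lopatto proved that the de Almeida-Thouless (AT) line \cite{AT} is exact \cite{LopAT} and that the support is connected, without a field \cite{Lop0} and with one \cite{Loph}. For $p\ge3$ in a field there is a replica analysis \cite{OF}. On the rigorous side, Jagannath and Tobasco \cite{JT} showed that for each model the AT criterion is correct outside a bounded set of parameters, while Mourrat and Schertzer \cite{MS} gave mixtures for which it fails. To our knowledge, no model with $p\ge3$ in a nonzero field has had the support of its Parisi measure determined throughout the glassy phase.

We first determine it for every mixture in a strong field (Theorem \ref{thm:strong}). Then we prove that, for the pure model and large $p$, our condition on the field is optimal up to an error $O(p)$ in $h^2$ (Theorem \ref{thm:weak} and Corollary \ref{cor:crit}). Lastly we pass to zero temperature (Theorem \ref{thm:zero}). In strong fields this verifies the no overlap gap hypothesis on which the algorithm of Sellke \cite{Sellke} rests.

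Our starting point is the method of Lopatto. The shape inequalities and the covariance identity used below are, apart from small variations, those of \cite{Lop0}, and the normalization of the spatial scale appears in \cite{Loph}. We include their proofs. Those papers establish the sign of a third derivative, which suffices when the covariance is quadratic. We need instead a lower bound uniform over all order parameters, a comparison that carries it to a nonzero field, and estimates on the smallest overlap which are sharp at all temperatures. These, and the converse, are the new steps.

In Section \ref{sec:strong} the estimates are derived first and then collected in statements. In Section \ref{sec:weak} each statement precedes its proof. The maximum principle arguments are in the appendix.

\section{The model and the related Hamilton-Jacobi package}

\begin{definition}
Let $\xi(q)=\sum_{p\ge2}c_p^2q^p$ be nonzero, with $\xi(2)<\infty$, and let $h>0$. For $\sigma\in\{-1,1\}^N$ and independent standard Gaussian couplings, the Hamiltonian and the pressure are
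\[
H_N(\sigma)=-\sum_{p\ge2}\frac{c_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p}-h\sum_i\sigma_i,
\qquad
\alpha=\lim_{N\to\infty}\frac1N\E\log\sum_\sigma e^{-\beta H_N(\sigma)}.
\]
The pure model is $\xi(q)=q^p/2$.
\end{definition}

The pure model has the normalization of \cite{ABBD}. Restricting the sum to distinct indices, as is done there, does not change $\alpha$. We write $Z$ for a standard Gaussian variable, $\varphi$ for its density and $\tail(\eta)=\Prob(Z>\eta)$. The letters $c,K$ denote positive \emph{absolute} constants, which may change from line to line.

\begin{definition}
The reduced field, the effective degree and the control parameter are
\[
\eta=\frac{h}{\sqrt{\xi'(1)}},\qquad L=1+\frac{\xi'''(1)}{\xi''(1)},\qquad \delta=L\,\eta^2\,\tail(\eta).
\]
\end{definition}

For the pure model $\eta^2=2h^2/p$ and $L=p-1$. In general $\xi''(1)\le L\xi'(1)$, by the Cauchy-Schwarz inequality.

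We use $t=\beta^2\xi'(q)$ as time, put $T=\beta^2\xi'(1)$, and identify $t$ with the overlap $q(t)$. Dots denote time derivatives and, except on $\xi$, primes denote space derivatives. Differentiating the inverse function gives
\begin{equation}\label{eq:q}
\dot q=\frac1{\beta^2\xi''(q)},\qquad \frac{\ddot q}{\dot q}=-\frac{\xi'''(q)}{\beta^2\xi''(q)^2}\le0,\qquad \dddot q\le\frac{3\ddot q^{\,2}}{\dot q}.
\end{equation}

\begin{definition}
For a probability measure $\mu$ on $[0,1]$ put $m(t)=\mu([0,q(t)])$. Let $u$ solve the viscous Hamilton-Jacobi equation
\begin{equation}\label{eq:pde}
\dot u+\tfrac12\big(u''+m\,u'^{\,2}\big)=0,\qquad u(T,x)=\log\cosh x .
\end{equation}
Write $B=u'$ and $C=u''$, and let $dX_t=mB(t,X_t)\,dt+dW_t$ with $X_0=\beta h$, where $W$ is a Brownian motion. We set
\[
\mathcal P(\mu)=\log2+u(0,\beta h)-\frac12\int_0^Tq\,m\,dt,\qquad \Gamma(t)=\E B(t,X_t)^2,\qquad f=\Gamma-q .
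\]
\end{definition}

It is known \cite{ACprop} that $u$ is even in $x$, that $|B|\le1$ and $0<C\le1$, and that the space derivatives of $u$ are bounded, continuous, and converge uniformly when $\mu$ converges weakly. By Gronwall's inequality, $X$ then converges too.

Inside expectations, functions are evaluated at $(t,X_t)$. It\^o's formula gives $dB=C\,dW$, $dC=-mC^2dt+C'dW$ and $dC'=-3mCC'dt+C''dW$, whence the following standard identities.

\begin{lemma}\label{lem:ito}
Put
\[
S_1=\E C^2,\qquad S_2=\E[C'^2-2mC^3],\qquad S_3=\E[C''^2-12mCC'^2+6m^2C^4].
\]
Then $\dot\Gamma=S_1$, the function $S_1$ is Lipschitz with right derivative $S_2$, and $\dot S_2=S_3-2\dot m\,\E C^3$ wherever $m$ is differentiable.
\end{lemma}

In the same way, the mean of any polynomial in $B,C,C',\dots$ is Lipschitz, with derivative $e_0+me_1$, where $e_0,e_1$ are means of the same kind.

\section{Thermodynamic limit}

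We take the following facts from the literature.

\begin{theorem}\label{thm:known}
\begin{itemize}
\item[(a)] The limit $\alpha$ exists and equals $\min\mathcal P$ {\rm\cite{GT,Guerra,Talagrand,Panchenko}}. The minimizer $\mu_\beta$, called the Parisi measure, is unique {\rm\cite{ACuniq}}.
\item[(b)] A measure $\mu$ equals $\mu_\beta$ if and only if every point of its support minimizes $t\mapsto\int_t^Tf$ on $[0,T]$ {\rm\cite{JT,Chen}}.
\item[(c)] $\beta\int(\xi(1)-\xi(q))\,d\mu_\beta(q)\le\sqrt{2\xi(1)\log2}$ {\rm\cite{ACzero}}.
\end{itemize}
\end{theorem}

Since $f(0)>0>f(T)$, the support of $\mu_\beta$ lies in $(0,1)$, and
\begin{equation}\label{eq:opt}
f=0,\qquad \dot f\le0\qquad\text{on the support of }\mu_\beta .
\end{equation}
We denote its extreme points by $q_0\le q_1$ and the corresponding times by $t_0\le t_1$.

The RS and 1-RSB free energies are the minima of $\mathcal P$ over measures with at most one and at most two atoms. Wherever $m(t)=1$ we have $B=\tanh x$, so for $\mu=\delta_Q$ the conditions (\ref{eq:opt}) read
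\begin{align}
Q&=\E\tanh^2\big(\beta h+\beta\sqrt{\xi'(Q)}Z\big),\label{eq:rs}\\
1&\ge\beta^2\xi''(Q)\,\E\sech^4\big(\beta h+\beta\sqrt{\xi'(Q)}Z\big).\label{eq:at}
\end{align}
Equation (\ref{eq:rs}) always has a solution in $(0,1)$, by the intermediate value theorem. We call a solution \emph{stable} if it satisfies the AT condition (\ref{eq:at}).

\begin{lemma}\label{lem:rs}
\begin{itemize}
\item[(a)] Let $Q$ be a stable solution and $t_0=\beta^2\xi'(Q)$. If the function $f$ of $\delta_Q$ is nonpositive on $[t_0,T]$, then $\mu_\beta=\delta_Q$.
\item[(b)] For fixed $\xi,h$ and large $\beta$ there is no stable solution, so $\mu_\beta$ is not a point mass.
\end{itemize}
\end{lemma}

\begin{proof}
On $(0,t_0)$ we have $m=0$, hence $\ddot f=\E C'^2-\ddot q\ge0$. As $f(t_0)=0$ and $\dot f(t_0)\le0$, we get $f\ge0$ on $[0,t_0]$, and Theorem \ref{thm:known}(b) gives (a).

For (b), the density of $h+sZ$ on $[-h/2,h/2]$ is bounded uniformly in $s>0$, so all solutions of (\ref{eq:rs}) tend to $1$ as $\beta\to\infty$. The expectation in (\ref{eq:at}) is then of order $1/\beta$, and the right side diverges.
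\end{proof}

\section{First regime: The strong field}\label{sec:strong}

A gap in the support forces $\dot f$ to have an interior maximum, where $\ddot f=0$ and $\dddot f\le0$. Our aim is to show that in a strong field $\ddot f=0$ forces $\dddot f>0$ at such a point.

\subsection{The shape of the solution}

Fix a time $t$, write $m=m(t)$, and define the following functions of $x$:
\[
z=-\frac{C'}{2C},\qquad a=mC,\qquad y=z-mB,\qquad J=y',\qquad \chi=\frac{C}{C(t,0)} .
\]
Thus $z'=a+J$, $a'=-2za$ and $\chi'=-2z\chi$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:back}
For every $\mu$ we have $B(t,\pm\infty)=\pm1$ and $C(t,0)\ge c\,(1+T-t)^{-1/2}$. For $x\ge0$,
\begin{equation}\label{eq:cone}
J\ge0,\qquad -2zJ\le J'\le zJ .
\end{equation}
\end{lemma}

For $x\ge0$ it follows that $z,y\ge0$, and that $z''=J'-2za$ lies between $-2zz'$ and $zz'$. In particular $\kappa^2:=z'(0)$ is positive: otherwise $z\equiv0$ by Gronwall's inequality, which contradicts $\int C\,dx=2$.

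We now measure $x$ in units of $1/\kappa$, dividing $z,y$ by $\kappa$ and $a,J$ by $\kappa^2$. The relations $y'=J$, $z'=a+J$, $a'=-2za$, $\chi'=-2z\chi$ and (\ref{eq:cone}) are unchanged, and $z'(0)=1$. Integrating the bounds on $z''$, and then using $(\log(1+z^2/2))'\le z$ for $x\ge0$, we find
\begin{equation}\label{eq:shape1}
1-z^2\le z'\le1+z^2/2\le\chi^{-1/2}.
\end{equation}
Hence $z\ge\tanh x$ for $x\ge0$, and $z\le\sqrt2\tan(x/\sqrt2)$ for $0\le x<\pi/\sqrt2$. Since $a(0)\le1$, this gives
\begin{equation}\label{eq:shape2}
a\le\chi\le\sech^2x\quad\text{on }\mathbb R,\qquad \chi\ge c\quad\text{on }[-2.1,\,2.1].
\end{equation}
Finally, $\int C\,dx=2$ yields, in the original units,
\begin{equation}\label{eq:kappa}
\kappa\le C(t,0)\le K\kappa,\qquad \kappa\ge c\,(1+T-t)^{-1/2}.
\end{equation}

\subsection{A uniform bound on the third derivative}

Suppose that $m$ vanishes on $[0,t_0)$, with $t_0>0$, and fix $t\ge t_0$. For the moment let $m$ be a step function. Let $\rho^b$ be the density of $X_t$ when the diffusion starts from $b$, and define $V=-(\log(e^{-mu}\rho^0))'$. The next lemma is also proved in the appendix.

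\begin{lemma}\label{lem:forw}
The function $V$ is odd, and $V'\ge0$, $V''\le0$ for $x\ge0$. The function $\log(\rho^{\beta h}/\rho^0)$ is Lipschitz with constant $\beta h/t_0$.
\end{lemma}

We pass to the normalized units, dividing $V$ by $\kappa$. The Lipschitz constant becomes $\ell=\beta h/(\kappa t_0)$. Let $\langle\cdot\rangle$ and $\langle\cdot\rangle_0$ be the averages with weights proportional to $C^2\rho^{\beta h}$ and $C^2\rho^0$. From $C'=-2zC$ and $C''=(4z^2-2z')C$ we obtain
\begin{equation}\label{eq:S}
S_2=2\kappa^2S_1\langle\Phi\rangle,\qquad S_3=\kappa^4S_1\langle A\rangle,
\end{equation}
where
\[
\Phi=2z^2-a,\qquad A=4(z'-2z^2)^2-48az^2+6a^2 .
\]

\paragraph{Removing the field.}
Put $w=y+V$, which is nonnegative and nondecreasing for $x\ge0$. The density of $\langle\cdot\rangle_0$ has logarithmic derivative $-(3z+w)$. It therefore equals $\chi^{3/2}\omega$, with $\omega$ even and nonincreasing in $|x|$. By (\ref{eq:shape2}) we have $\int_0^1\omega\le K$, so the integral of $\omega$ over every unit interval is at most $K$.

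If $|F|\le1/\chi$, then $|F|\chi^{3/2}\le2e^{-|x|}$. For $\ell\le1/2$, the ratio $\rho^{\beta h}/\rho^0$, divided by its value at the origin, differs from $1$ by at most $\ell|x|e^{|x|/2}$. Integrating these bounds for $F$ and for the constant $1$, we get for $\ell\le c$
\begin{equation}\label{eq:tilt}
\langle|F|\rangle_0\le K,\qquad |\langle F\rangle-\langle F\rangle_0|\le K\ell .
\end{equation}
By (\ref{eq:shape1}), this applies to constant multiples of $\Phi$, $A$, $z^2$, $z'$, $a$, $J$ and $\chi^{-1/2}$.

\paragraph{The covariance identity.}
Let $\mathcal DF=F'-(3z+w)F$. All the functions below grow at most polynomially and $\rho^0$ has Gaussian tails (see the appendix), so $\langle\mathcal DF\rangle_0=0$. Put $G=z^2+a$ and $U=z^2+zw-J$. Using $w'=J+V'$ we compute
\begin{align*}
\mathcal Dz&=-\Phi-U, & \mathcal D(z^3)&=3z^2(a+J)-3z^4-wz^3,\\
\mathcal Dw&=J-3zw-(w^2-V'), & \mathcal D(za)&=a^2+aJ-5az^2-wza,
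\end{align*}
and $\mathcal D(w\Phi)=J\Phi+zw(9a+4J-6z^2)-\Phi(w^2-V')$. Since
\[
A=16z^4-64az^2+10a^2-16z^2J+8aJ+4J^2,
\]
comparing coefficients gives
\begin{equation}\label{eq:identity}
A=2U(G-2J)+\Phi\,(G+w^2-V')+\mathcal D\big(11za-4z^3+w\Phi\big).
\end{equation}
For $x\ge0$, (\ref{eq:cone}) gives
\[
G'=2zJ\ge0,\qquad \Phi'=z(6a+4J)\ge2G',\qquad (G-2J)'\ge0,\qquad U'\ge2zz'-J'\ge0 .
\]
The function $w^2-V'$ is also nondecreasing there, by Lemma \ref{lem:forw}. All five functions are even, so any two of them have nonnegative covariance. Moreover
\[
\langle U\rangle_0=-\langle\Phi\rangle_0,\qquad \langle w^2-V'\rangle_0=\langle J-3zw\rangle_0,\qquad 0\le\langle zw\rangle_0\le\langle z'\rangle_0\le K .
\]
Averaging (\ref{eq:identity}), we conclude that
\begin{equation}\label{eq:cov}
\langle A\rangle_0\ge\Cov_0(\Phi,G)-K|\langle\Phi\rangle_0| .
\end{equation}

\paragraph{The uniform margin.}
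Let $s=\langle z^2\rangle_0$. We have $\langle\Phi\rangle_0=-\langle U\rangle_0\le\langle J\rangle_0-s$. By (\ref{eq:shape1}) we also have $\langle\Phi\rangle_0\le\langle J\rangle_0+3s-1$. Eliminating $s$,
\begin{equation}\label{eq:J}
\langle\Phi\rangle_0\le\langle J\rangle_0-\tfrac14 .
\end{equation}
If $s\le1/20$, Jensen's inequality and $a\le1$ give directly
\[
\langle A\rangle_0\ge4(1-3s)^2-48s\ge0.49 .
\]

Suppose instead that $s>1/20$ and $|\langle\Phi\rangle_0|\le1/8$, so that $\langle J\rangle_0\ge1/8$. By (\ref{eq:cone}) we have $J(0)\chi\le J\le J(0)\chi^{-1/2}$. The upper bound and (\ref{eq:tilt}) give $J(0)\ge c$. The lower bound then gives $G'\ge cx$ on $[0,1]$. Next, $z^2\le1/50$ on $[0,1/10]$ and $z^2\chi^{3/2}\le2\sech^2x$ everywhere, so that
\[
\tfrac1{20}<s\le\tfrac1{50}+4\,\omega(\tfrac1{10}).
\]
The density of $\langle\cdot\rangle_0$ is thus at least $c$ on $[0,1/10]$. As $\Phi'\ge2G'$, we find $\Cov_0(\Phi,G)\ge2\,\mathrm{Var}_0(G)\ge c$.

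In both cases, using (\ref{eq:cov}) in the second, $\langle A\rangle_0\ge c$ as soon as $|\langle\Phi\rangle_0|$ is below an absolute constant. If $m(t)=1$, then $C=\sech^2x$, $\kappa=1$ and $J=0$, and (\ref{eq:J}) gives $\langle\Phi\rangle_0\le-1/4$. By (\ref{eq:tilt}), both conclusions pass to $\langle\cdot\rangle$ for small $\ell$, with halved constants.

For a general $\mu$, we move its mass to the right onto a fine grid containing $t$ and $T$. This preserves $m(t)$ and the vanishing of $m$ before $t_0$. As the mesh shrinks, $\kappa,S_1,S_2,S_3$ converge. Decreasing the constant once more, we have proved the following.

\begin{proposition}\label{prop:third}
There is an absolute constant $c_1>0$ with this property. Let $m$ vanish on $[0,t_0)$, let $t\ge t_0>0$, and assume $\beta h/t_0\le c_1\kappa(t)$.
\begin{itemize}
\item[(a)] If $|S_2|\le c_1\kappa^2S_1$, then $S_3\ge c_1\kappa^4S_1$.
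\item[(b)] If $m(t)=1$, then $S_2\le-S_1/4$.
\end{itemize}
\end{proposition}

\subsection{The replica symmetric region}

From now on in this section $\eta\ge2$. We set
\[
D=\beta^2\xi''(1),\qquad \lambda=\beta h/T=\eta/\sqrt T .
\]
The drift of $X$ is nonnegative as long as $X\ge0$, whatever $\mu$ is. Comparison with $\beta h+W$ and the reflection principle give, for $x\ge0$,
\begin{equation}\label{eq:hit}
\Prob(X_t\le x)\le2\tail\Big(\frac{\beta h-x}{\sqrt t}\Big),\qquad \Prob(X_t\le x)\le2\tail(\eta)\,e^{5\lambda x/4}.
\end{equation}
For the second bound we apply the reflection principle on all of $[0,T]$ and use $\varphi/\tail\le\eta+1/\eta\le5\eta/4$ on $(-\infty,\eta]$.

Assume that $D\tail(\eta)\le1/100$. Take any solution $Q$ of (\ref{eq:rs}), and let $\mu=\delta_Q$ and $t_0=\beta^2\xi'(Q)$. Let $t\in[t_0,T)$ be a zero of $f$. We claim that $\dot f(t)<0$, that is, $\beta^2\xi''(q(t))\,\E\sech^4X_t<1$.

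If $\lambda\le2$, then (\ref{eq:hit}) gives
\[
\E\sech^4X_t\le\int_0^\infty64e^{-4x}\,\Prob(X_t\le x)\,dx\le86\,\tail(\eta),
\]
and the claim follows.

If $\lambda>2$, put $v=T-t$. Since $\cosh^2x\ge2|x|$, we have $\sech^2x\le1/(2v)$ for $x\ge v$. Also $\E\sech^2X_t=1-q(t)$, because $f(t)=0$. Therefore
\[
\E\sech^4X_t\le\frac{1-q(t)}{2v}+\Prob(X_t\le v).
\]
Convexity of $\xi'$ gives $\beta^2\xi''(q)(1-q)\le v$. Furthermore $\beta h-v\ge\lambda(T-v/2)\ge\lambda\sqrt{Tt}=\eta\sqrt t$, so $\Prob(X_t\le v)\le2\tail(\eta)$. Hence $\beta^2\xi''(q)\E\sech^4X_t\le\frac12+\frac1{50}$, which proves the claim.

Thus $Q$ is stable and $f<0$ on $(t_0,T]$. Lemma \ref{lem:rs} yields the following.

\begin{proposition}\label{prop:high}
If $\eta\ge2$ and $\beta^2\xi''(1)\tail(\eta)\le1/100$, then $\mu_\beta=\delta_Q$, where $Q$ is a stable solution of {\rm(\ref{eq:rs})}.
\end{proposition}

\subsection{Extension to the broken replica symmetry region}

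Now let $D\tail(\eta)>1/100$, and let $\delta$ be smaller than a suitable absolute constant. Since $D\le LT$, we have $\lambda^2\le L\eta^2/D\le100\,\delta\le1$.

Let $\mu$ be either $\mu_\beta$, or $\delta_Q$ with $Q$ a solution of (\ref{eq:rs}). In both cases $\Gamma(t_0)=q_0$ at the lowest point of the support. As $B(t,X_t)$ is a martingale, (\ref{eq:hit}) gives
\[
1-q_0\le2\,\E(1-\tanh X_T)\le4\,\Prob(X_T\le0)+2\int_0^\infty\sech^2x\;\Prob(X_T\le x)\,dx\le K\tail(\eta).
\]
We draw three consequences for $t\in[t_0,T]$:
\begin{itemize}
\item $T-t_0\le D(1-q_0)\le KD\tail(\eta)\le K\delta T$, so $t_0\ge T/2$;
\item $\kappa(t)^{-2}\le K(1+T-t_0)\le KD\tail(\eta)$, by (\ref{eq:kappa});
\item $\xi''(q)\ge\xi''(1)(1-KL\tail(\eta))\ge\xi''(1)/2$, so $|\ddot q|/\dot q\le4L/D$, by (\ref{eq:q}).
\end{itemize}
Since $\beta h/t_0\le2\lambda$ and $\lambda^2D\le L\eta^2$, they combine into
\begin{equation}\label{eq:small}
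\Big(\frac{\beta h}{t_0}\Big)^2\le K\delta\,\kappa^2,\qquad \frac{|\ddot q|}{\dot q}\le K\delta\,\kappa^2 .
\end{equation}
So Proposition \ref{prop:third} applies on all of $[t_0,T]$. By (\ref{eq:q}) we also have $\dddot q\le K\delta^2\kappa^4\dot q$. We obtain, on this interval,
\begin{align}
S_1\ge\dot q\ \text{ and }\ S_2=\ddot q\quad&\Longrightarrow\quad S_3-\dddot q\ge\tfrac12c_1\kappa^4S_1,\label{eq:key1}\\
S_1=\dot q\ \text{ and }\ m(t)=1\quad&\Longrightarrow\quad S_2<\ddot q .\label{eq:key2}
\end{align}

\paragraph{Stable solutions are optimal.}
Let $\mu=\delta_Q$ with $Q$ stable. Then $\dot f(t_0)\le0$, and by (\ref{eq:key2}) every zero of $\dot f$ in $[t_0,T)$ is crossed downwards. So $\dot f\le0$ and $f\le0$ on $[t_0,T]$. Lemma \ref{lem:rs} gives $\mu_\beta=\delta_Q$.

\paragraph{There is no gap.}
Let $\mu=\mu_\beta$, and suppose that $t_-<t_+$ are points of the support with no mass between them. By (\ref{eq:opt}), $\dot f$ has mean zero on $[t_-,t_+]$ and is nonpositive at both ends. It therefore attains its maximum at an interior point, where $\dot f\ge0$, $\ddot f=0$ and $\dddot f\le0$. Since $m$ is constant on the gap, this contradicts Lemma \ref{lem:ito} and (\ref{eq:key1}). The support is thus $[q_0,q_1]$.

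\paragraph{The density and the atoms.}
Suppose that $q_0<q_1$. Then $f=0$ on $[t_0,t_1]$, so $S_1=\dot q$ and $S_2=\ddot q$ on $[t_0,t_1)$. The second equality reads
\[
m(t)=\frac{\E C'^2-\ddot q}{2\,\E C^3}.
\]
This shows that $m(t_0)>0$, so $q_0$ is an atom. It also shows that $m$ is Lipschitz on $(t_0,t_1)$. By the observation following Lemma \ref{lem:ito}, if $m$ is $C^k$ then the right side is $C^{k+1}$, so $m$ is smooth.

Differentiating $S_2=\ddot q$ gives $2\dot m\,\E C^3=S_3-\dddot q$. Since $C\le C(t,0)\le K\kappa$, (\ref{eq:key1}) yields $\dot m\ge c\kappa^3$. We convert this into a density in $q$ using (\ref{eq:kappa}), $T-t\le D(1-q)$ and $dt/dq\ge D/2$. Finally, if $m(t_1-)$ were $1$, continuity would give $S_1=\dot q$ and $S_2=\ddot q$ at $t_1$, against (\ref{eq:key2}). So $q_1$ is an atom too.

Together with Proposition \ref{prop:high} and Lemma \ref{lem:rs}(b), this proves our first main result.

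\begin{theorem}\label{thm:strong}
There are absolute constants $\delta_0,c>0$ such that the following holds for every mixture $\xi$, every field with $\eta\ge2$ and $L\eta^2\tail(\eta)\le\delta_0$, and every $\beta>0$.
\begin{itemize}
\item[(a)] If {\rm(\ref{eq:rs})} has a solution $Q$ satisfying the AT condition {\rm(\ref{eq:at})}, then $\mu_\beta=\delta_Q$.
\item[(b)] Otherwise, and in particular for all large $\beta$, the support of $\mu_\beta$ is an interval $[q_0,q_1]$ with $0<q_0<q_1<1$. Both ends are atoms. On $(q_0,q_1)$ the measure has a smooth density, which satisfies
\begin{equation}\label{eq:density}
\frac{d\mu_\beta}{dq}\ge\frac{c\,\beta^2\xi''(1)}{\big(1+\beta^2\xi''(1)(1-q)\big)^{3/2}} .
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
The minimizer is unique, and the measures with at most $k+1$ atoms form a compact set. So in case (b) the $k$-RSB pressure is strictly larger than $\alpha$ for every $k$. In a strong field the 1-RSB formula is therefore correct only when it reduces to the RS one. At zero field, by contrast, mixtures with exactly $k$ steps exist for every $k$ {\rm\cite{ALdepth}}.
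\end{remark}

\section{Second regime: Below the critical field}\label{sec:weak}

\subsection{The smallest overlap is isolated}

\begin{theorem}\label{thm:weak}
There is an absolute constant $K_0$ such that the following holds for the pure model, whenever $h>0$ and $p(1+\eta)\varphi(\eta)\ge K_0$.
\begin{itemize}
\item[(a)] For every $\beta>0$, the smallest overlap $q_0$ is an isolated point of the support of $\mu_\beta$, and $\beta^2\xi''(q_0)\,\E C(t_0,X_{t_0})^2<1$. Hence the support is disconnected whenever it is not a single point, and in particular for all large $\beta$.
\item[(b)] For some $\beta$, equation {\rm(\ref{eq:rs})} has a solution satisfying {\rm(\ref{eq:at})} strictly, although $\mu_\beta$ is not a point mass.
\end{itemize}
\end{theorem}

The theorem rests on a lemma about a single time, at which the law of $X$ is Gaussian. We state it in a form that also applies at zero temperature.

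\begin{lemma}\label{lem:marginal}
Let $\xi(q)=q^p/2$, $q_0\in(0,1)$, $t_0=\beta^2\xi'(q_0)$ and $X=\beta h+\sqrt{t_0}Z$. Let $B$ be smooth and odd, with $B(\infty)=1$ and $C=B'>0$. Let $m\ge0$ be such that {\rm(\ref{eq:cone})} holds. Assume that, with all functions evaluated at $X$,
\begin{equation}\label{eq:hyp}
\E B^2=q_0,\qquad \beta^2\xi''(q_0)\,\E C^2=1,\qquad \E[C'^2-2mC^3]\le0,\qquad \beta\,\E C\le3 .
\end{equation}
Then $p(1+\eta)\varphi(\eta)<K_0$, for an absolute constant $K_0$.
\end{lemma}

\begin{proof}
Since $(1+\eta)\varphi(\eta)\le1$, we may assume that $p$ is large. The bounds (\ref{eq:shape1}), (\ref{eq:shape2}) and $\kappa\le C(0)\le K\kappa$ follow from (\ref{eq:cone}) as before.

We work in normalized units, with $Y=\kappa X$. This variable is Gaussian with variance $s^2=\kappa^2t_0$ and mean $\ell s^2$, where $\ell=\beta h/(\kappa t_0)$. Put $\eta_0=\ell s=\beta h/\sqrt{t_0}$ and $\Pi=\Prob(|Y|\le2)$. Let $\langle\cdot\rangle$ be the average with weight proportional to $\chi^2\exp(\ell x-x^2/2s^2)$.

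\emph{Step 1: the weight is localized.} The third hypothesis says that
\begin{equation}\label{eq:za}
2\langle z^2\rangle\le\langle a\rangle .
\end{equation}
As $z^2\ge\tanh^2x$ and $a\le\sech^2x$, we get $\langle z^2\rangle\le1/2$ and $\langle\tanh^2x\rangle\le1/3$. Since $\tanh^21>5/9$, the interval $[-1,1]$ has weight at least $2/5$.

The weight is log-concave, because $z'\ge0$. A log-concave density is bounded by the reciprocal of its standard deviation, so the variance is at most $25$. Chebyshev's inequality then bounds the mean, and $\langle x^2\rangle\le K$. Using (\ref{eq:shape2}) we also find
\begin{equation}\label{eq:Pi}
c\,\Pi\le\E\chi(Y)^2\le\tfrac52\,\Prob(|Y|\le1).
\end{equation}
If $\ell s^2\ge2$, shifting $[-1,1]$ to $[0,2]$ multiplies the Gaussian density by at least $e^{\ell-3/(2s^2)}$. Comparing with (\ref{eq:Pi}), we have in all cases
\begin{equation}\label{eq:ell}
\ell\le K+2/s^2 .
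\end{equation}

\emph{Step 2: $s$ is large.} We have $\E C\ge c\kappa\Pi$ and $\E C^2\le K\kappa^2\Pi$. Moreover $1-q_0=\E(1-B^2)\ge c\,\Pi$, because $\int_2^{2.1}\chi\ge c$. The second and fourth hypotheses give
\[
\Pi\le K\frac{(\E C)^2}{\E C^2}\le K\xi''(q_0)\le Kp^2e^{-c(p-2)\Pi},
\]
so $\Pi\le K\log p/p$. On the other hand, by (\ref{eq:ell}) the mean of $Y$ lies in $[0,2+Ks^2]$. If $s\le s_0$, this bounds $\Pi$ below by a positive number depending only on $s_0$. Hence $s$ exceeds any prescribed absolute constant once $p$ is large, and then $\ell\le K$.

\emph{Step 3: the profile decays faster than the tilt grows.} Integration by parts gives
\[
\langle F'\rangle=\langle F\,(4z+x/s^2-\ell)\rangle\qquad\text{for }F=1,\ z,\ z^3 .
\]
By (\ref{eq:shape1}) the integrals converge and there are no boundary terms. For $F=z^3$, using $xz\ge0$ and $z'\le1+z^2/2$, we get $\frac52\langle z^4\rangle\le3\langle z^2\rangle+\ell\langle|z|^3\rangle$. So $\langle z^4\rangle\le K$. The other two choices give
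\[
\langle z\rangle=\frac\ell4+O(s^{-2}),\qquad \langle z'\rangle=4\langle z^2\rangle-\frac{\ell^2}4+O(s^{-2}).
\]
By (\ref{eq:za}), $\langle z'\rangle\ge\langle a\rangle\ge2\langle z^2\rangle$. Thus $\langle z^2\rangle\ge\ell^2/8-O(s^{-2})$, and $G=z^2+a$ satisfies
\[
\langle G\rangle\ge3\langle z^2\rangle\ge\tfrac38\ell^2-O(s^{-2}).
\]
The function $G$ is nondecreasing in $|x|$, and $\langle G^2\rangle$ and $\langle x^2\rangle$ are bounded. By Cauchy-Schwarz, for every $r>0$,
\[
\langle G\rangle\le G(r)+K/r\le z(r)^2+\sech^2r+K/r .
\]
For an absolute $r$ and large $s$ we therefore have $z(r)^2\ge\frac38\ell^2-\frac1{100}$ and $z(r)\ge\tanh r\ge0.95$. Using the first bound if $\ell\ge3/2$, and the second otherwise, we get $2z(r)\ge\ell+1/4$. As $z$ is nondecreasing and $r,\ell\le K$,
\[
\chi(x)\le Ke^{-(\ell+1/4)|x|},\qquad 1-B^2\le K\int_{|x|}^\infty\chi\le Ke^{-(\ell+1/4)|x|}.
\]

\emph{Step 4: conclusion.} Let $g=\varphi(\eta_0)/s$ be the density of $Y$ at the origin. That density is at most $ge^{\ell x}$ everywhere and at least $cg$ on $[-2,2]$. By Step 3, $1-q_0\le Kg$. By (\ref{eq:Pi}) and the second hypothesis,
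\[
c\,s^2g\le t_0\,\E C^2=\frac{\xi'(q_0)}{\xi''(q_0)}=\frac{q_0}{p-1}.
\]
Hence $p\,s\,\varphi(\eta_0)\le K$ and $p(1-q_0)\le K/s^2$. It follows that
\[
\eta_0^2\ge\eta^2=\eta_0^2\,q_0^{p-1}\ge\eta_0^2-K\eta_0^2/s^2=\eta_0^2-K\ell^2\ge\eta_0^2-K .
\]
So $\varphi(\eta)\le K\varphi(\eta_0)$ and $1+\eta\le1+\ell s\le Ks$. Multiplying these bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Suppose that $\dot f(t_0)=0$. The right derivative of $\dot f$ at $t_0$ is then nonpositive. Indeed, otherwise $f>0$ just after $t_0$, and $t_0$ would not minimize $\int_t^Tf$. So $S_2\le\ddot q\le0$, and the first three conditions in (\ref{eq:hyp}) hold.

For the last one, recall that $\frac{d}{dt}\E C=-m\dot\Gamma$ and that $\E C=1-\Gamma$ at time $T$. Integrating by parts and using (\ref{eq:opt}),
\[
\E C(t_0,X_{t_0})=1-\Gamma(T)+\int_0^Tm\dot\Gamma\,dt=\int(1-q)\,d\mu_\beta .
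\]
By Theorem \ref{thm:known}(c),
\begin{equation}\label{eq:energy}
\beta\int(1-q)\,d\mu_\beta\le\beta\int(1-q^p)\,d\mu_\beta\le2\sqrt{\log2}<2 .
\end{equation}
Lemma \ref{lem:marginal} now contradicts our assumption on $h$. Hence $\dot f(t_0)<0$, and $t_0$ is an isolated zero of $f$. With Lemma \ref{lem:rs}(b), this proves (a).

For (b), note that when $\beta^2\xi''(1)<1$ we have $\dot f<0$ everywhere, so $\mu_\beta$ is a point mass. The set of $\beta$ for which $\mu_\beta$ is a point mass is closed, since $\alpha$ and $\min_Q\mathcal P(\delta_Q)$ are continuous in $\beta$. Let $\beta_c$ be the infimum of its complement, which is finite by Lemma \ref{lem:rs}(b).

At $\beta_c$ the measure is some $\delta_Q$, and by (a) the inequality (\ref{eq:at}) is strict. The $Q$-derivative of the right side of (\ref{eq:rs}) is
\[
\beta^2\xi''(Q)\,\E[3\sech^4-2\sech^2]\le\beta^2\xi''(Q)\,\E\sech^4<1 .
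\]
By the implicit function theorem, a strictly stable solution exists for all $\beta$ near $\beta_c$. These values include some for which $\mu_\beta$ is not a point mass.
\end{proof}

\begin{corollary}\label{cor:crit}
There are absolute constants $K,p_0$ such that, for the pure model with $p\ge p_0$, Theorem \ref{thm:strong} applies when
\[
h^2\ge p\log p+\tfrac12p\log\log p+Kp,
\]
and Theorem \ref{thm:weak} applies when
\[
0<h^2\le p\log p+\tfrac12p\log\log p-Kp .
\]
\end{corollary}

\begin{proof}
At $\eta^2=2\log p+\log\log p+k$, with $k$ fixed, $p\eta\varphi(\eta)\to e^{-k/2}/\sqrt\pi$ as $p\to\infty$. We have $\delta\le p\eta\varphi(\eta)$. Both $\eta\varphi(\eta)$ and $(1+\eta)\varphi(\eta)$ decrease for $\eta\ge1$, and the latter is bounded below on $[0,1]$. It remains to recall that $\eta^2=2h^2/p$.
\end{proof}

\subsection{Ground states and message passing}

At zero temperature one takes $\beta=1$ in the definition of time, replaces $\log\cosh x$ by $|x|$ in (\ref{eq:pde}), and replaces $m$ by a nonnegative, nondecreasing, right-continuous and integrable function $\gamma(q)$ on $[0,1)$. We use the following results.
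\begin{itemize}
\item[(Z1)] The corresponding functional has a unique minimizer $\gamma_*$. It is the almost everywhere limit of $\beta\mu_\beta([0,q])$ along a sequence $\beta\to\infty$ \cite{ACzero,CHL}. It has infinitely many points of increase \cite{ACZ}, so $q_*=\inf\{q:\gamma_*(q)>0\}<1$.
\item[(Z2)] Away from the final time, the space derivatives of $u$ are continuous and bounded, and they converge when $\gamma$ is approximated by step functions. The It\^o formulas leading to Lemma \ref{lem:ito} remain valid \cite{CHL,AMS}.
\item[(Z3)] Following \cite{Sellke}, the model has \emph{no overlap gap} if $f$ vanishes for $q\in[q_*,1)$. This holds if $\gamma_*$ is strictly increasing there. In that case, for each $\varepsilon>0$, an efficient approximate message passing (AMP) algorithm finds $\sigma$ with $H_N(\sigma)\le\min H_N+\varepsilon N$, with probability tending to one. If the property fails and $\xi$ is an even polynomial, there is an $\varepsilon>0$ for which every AMP algorithm, with Lipschitz nonlinearities and a number of steps independent of $N$, misses this level with probability tending to one \cite{Sellke,GJ}.
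\end{itemize}

\begin{theorem}\label{thm:zero}
\begin{itemize}
\item[(a)] Under the hypotheses of Theorem \ref{thm:strong} there is no overlap gap, so AMP finds approximate ground states.
\item[(b)] Under the hypotheses of Theorem \ref{thm:weak} the no overlap gap property fails. For even $p$, AMP does not find approximate ground states.
\end{itemize}
\end{theorem}

\begin{proof}
(a) For large $\beta$ we are in case (b) of Theorem \ref{thm:strong}. At $t_1$ we have $C=1-B^2$, so by (\ref{eq:opt})
\[
1-q_1=\E C\le\sqrt{S_1}\le\big(\beta^2\xi''(q_1)\big)^{-1/2}.
\]
Since $\xi''(q_1)\ge\xi''(1)/2$, we get $q_1\to1$. Pass to a subsequence of the sequence in (Z1) along which $q_0$ tends to some $q_\infty$. Then $\gamma_*=0$ on $[0,q_\infty)$. Multiplying (\ref{eq:density}) by $\beta$ and taking the limit gives
\[
d\gamma_*\ge c\,\xi''(1)^{-1/2}(1-q)^{-3/2}\,dq\qquad\text{on }(q_\infty,1).
\]
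So $q_*=q_\infty$ and $\gamma_*$ is strictly increasing on $[q_*,1)$. Now (Z3) applies.

(b) We first extend Lemma \ref{lem:back}. The rescaling $u\mapsto\beta^{-1}u(\beta^2t,\beta x)$ preserves (\ref{eq:cone}). It turns (\ref{eq:pde}) into the equation with terminal datum $\beta^{-1}\log\cosh\beta x$ and a coefficient bounded by $\beta$. For a step function $\gamma$ we let $\beta\to\infty$ in the Cole-Hopf formula, and then we use (Z2). This gives (\ref{eq:cone}) for $\gamma_*$ at every $t<T$. The lower bound on $B$ from the appendix also passes to the limit, so $B(t,\infty)=1$. Positivity of $C$ follows from $C(t,x)\ge\E[C(t',X_{t'})\mid X_t=x]$ for $t<t'<T$.

Suppose now that $f=0$ for $q\in[q_*,1)$. Then $q_*>0$, because $f(0)>0$. At $t_0=\xi'(q_*)$ the first three conditions in (\ref{eq:hyp}) hold, with $\beta=1$, $q_0=q_*$ and $m=\gamma_*(q_*)$. Since $S_1=\dot q$ on $[t_0,T)$, for every $t$ in this interval
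\[
\E C(t_0,X_{t_0})=\E C(t,X_t)+\int_{q_*}^{q(t)}\gamma_*\le\xi''(q(t))^{-1/2}+\int_0^1\gamma_* .
\]
The last integral is at most $2$, by (\ref{eq:energy}) and Fatou's lemma. Letting $t\to T$ gives the fourth condition, as $\xi''(1)\ge1$. Lemma \ref{lem:marginal} then contradicts the hypothesis on $h$, and (Z3) concludes.
\end{proof}

\section{Conclusions}

A strong field gives every Ising p-spin glass the kind of order parameter found in the SK model: a single overlap when the AT condition holds, and a full interval of overlaps when it does not. For the pure model with large $p$ this behavior is lost at $h^2=p\log p+\frac12p\log\log p+O(p)$. Below that field, broken symmetry always comes with a gap. For even mixtures the averaged overlap distribution converges to $\mu_\beta$ \cite{ALoverlap}, so in that case these are also statements about the overlap of two replicas.

Several questions remain. We have not computed the absolute constants, and we do not resolve the window of width $O(p)$ in $h^2$. Theorem \ref{thm:strong} holds for every $p$, but Theorem \ref{thm:weak} only for large $p$; for $p=2$ the result of \cite{Loph} covers all fields and is stronger than ours. Below the critical field we have not described the measure beyond its first gap. It is natural to expect a support of the form $\{q_0\}\cup[q',q'']$, as at zero field, but we have not proved this.

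\appendix
\section{Shape inequalities for the backward and forward equations}

We use the following consequence of the Feynman-Kac formula. Let $g$ be a bounded solution of $\partial_\tau g=\frac12g''+b_1g'+b_0g+b$, with $b_1$ Lipschitz in space and $b_0$ bounded. If the initial datum and $b$ have a common sign, then $g$ keeps that sign. The same holds on the half-line $x\ge0$ when $g$ vanishes at the origin.

\begin{proof}[Proof of Lemma \ref{lem:back}]
By approximation, we may take $m$ to be a step function. Put $\tau=T-t$. We have $\partial_\tau B=\frac12B''+mBC$, and the last term is nonnegative for $x\ge0$. So $B(t,x)\ge\E\tanh(x+\sqrt\tau Z)$ for $x\ge0$, with equality at the origin. This gives $B(t,\infty)=1$ and $C(t,0)\ge\E\sech^2(\sqrt\tau Z)\ge c(1+\tau)^{-1/2}$.

Next we check boundedness. We have
\[
C(t,x)=\E\Big[\sech^2(X_T)\,\exp\int_t^TmC(r,X_r)\,dr\,\Big|\,X_t=x\Big],
\]
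and the drift of $X$ is bounded by $1$. So $C/\sech^2x$ is bounded above and below by constants depending on $T$. Each space derivative of $C$ solves a linear equation with bounded coefficients, whose source is a sum of products of lower derivatives of $C$. By induction, each is $O(\sech^2x)$. Hence $z$, $y$, $J$ and their derivatives are bounded.

Where $m$ is constant, (\ref{eq:pde}) gives $\partial_\tau B=-Cy$. Differentiating in space gives $\partial_\tau\log C=2zy-J$ and $\partial_\tau z=\frac12J'-(zy)'$. In terms of $\mathcal L=\partial_\tau-\frac12\partial_x^2+(z+y)\partial_x$, these lead to
\[
\mathcal Lz=2za,\qquad \mathcal LJ=-(a+2J)J,\qquad \mathcal LJ'=-(2a+6J)J'+2zaJ .
\]
For $g_k=J'-kzJ$ we then find
\[
\mathcal Lg_k=\big[(k-2)a+(k-6)J\big]g_k+zJ\big[(k-1)(k-2)a+k(k-4)J\big].
\]
At $\tau=0$, with $m=1$, we have $J=0$. When $m$ drops by $\varepsilon$ as $\tau$ increases, $z$ is unchanged, $J$ increases by $\varepsilon C$, and $g_k$ changes by $-\varepsilon(k+2)zC$.

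It follows first that $J\ge0$ at all times, and hence that $z\ge0$ for $x\ge0$. On this half-line the source term is $-3zJ^2\le0$ for $k=1$ and $12zJ(a+J)\ge0$ for $k=-2$. The functions $g_k$ are odd, and their jumps have the matching signs. Therefore $g_1\le0\le g_{-2}$, which is (\ref{eq:cone}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:forw}]
Let $\psi^b=e^{-mu}\rho^b$. Just before $t_0$ this is the Gaussian density with mean $b$ and variance $t_0$. By (\ref{eq:pde}) and the Fokker-Planck equation, $\psi^b$ solves the heat equation $\dot\psi=\frac12\psi''$ where $m$ is constant. At a jump of $m$ of size $\varepsilon_j$, at time $s_j$, it is multiplied by $e^{-\varepsilon_ju(s_j,\cdot)}$.

Thus $\psi^0(t,x)$ is the heat kernel times the mean of $\exp(-\sum_j\varepsilon_ju(s_j,\cdot))$ along a Brownian bridge from $0$ to $x$. The bridge is affine in $x$, and $u$ has bounded derivatives. So $V-x/t$ is bounded together with all its derivatives, and $\rho^0$ has Gaussian tails.

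Initially $V=x/t_0$. A jump adds $\varepsilon_jB$, which is odd, increasing, and concave for $x\ge0$. Between jumps $\dot V=\frac12V''-VV'$, so that
\[
\big(\partial_t-\tfrac12\partial_x^2+V\partial_x\big)V'=-V'^2,\qquad
\big(\partial_t-\tfrac12\partial_x^2+V\partial_x\big)V''=-3V'V'' .
\]
The maximum principle preserves $V'\ge0$ on $\mathbb R$ and $V''\le0$ for $x\ge0$. In particular $\psi^0$ is log-concave.

Let $R=\psi^{\beta h}/\psi^0=\rho^{\beta h}/\rho^0$. At $t_0$ its logarithm is affine with slope $\beta h/t_0$, and jumps leave $R$ unchanged. A heat step of length $s$ replaces $R(x)$ by $\E R(Y_x)$, where $Y_x$ has density proportional to $\psi^0(v)e^{-(x-v)^2/2s}$ in the variable $v$.

For $\Delta>0$, the likelihood ratio of $Y_{x+\Delta}$ to $Y_x$ is increasing. That of $Y_{x+\Delta}-\Delta$ to $Y_x$ is proportional to $\psi^0(v+\Delta)/\psi^0(v)$, which is nonincreasing by log-concavity. Under the quantile coupling, therefore, $Y_x\le Y_{x+\Delta}\le Y_x+\Delta$. So the Lipschitz constant of $\log R$ does not increase.
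\end{proof}

\end{document}
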